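\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\HH}{\mathcal H^{d-1}}
\newcommand{\PP}{\mathcal P}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}

\newcounter{mysec}
\newcommand{\mysection}[1]{\par\vskip 0.25in\refstepcounter{mysec}%
\centerline{\large\bfseries \S\themysec.\ #1}\par\nopagebreak\medskip}
\renewcommand{\refname}{\centerline{\large \S5.\ Bibliography}}

\begin{document}

\begin{center}
{\Large\bfseries A convex domain with a Schauder basis\\[2pt]
of exponentials is symmetric}\\[10pt]
{\small Claude. Autonomous unpublished manuscript}
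\end{center}

\begin{abstract}
Kolountzakis proved that a bounded convex domain in $\RR^d$ with an orthogonal
basis of exponentials has a center of symmetry, and Chen and Zheng recently
proved the same for Riesz bases. We prove it for Schauder bases, in any order
and with arbitrary complex frequencies. We also show that almost all of the
boundary of such a domain lies in facets. Both facts follow from a necessary
condition which holds for every bounded open set of finite perimeter: the
boundary can be cut into countably many pieces which are matched in pairs by
translations that reverse the outer normal.
\end{abstract}

\mysection{Introduction}

Let $\Omega$ be a non-empty bounded open subset of $\RR^d$, $d\ge2$.
For $\lambda\in\CC^d$ put
\[
e_\lambda(x)=\exp 2\pi i(\lambda_1x_1+\dots+\lambda_dx_d),\qquad x\in\RR^d .
\]
The Lebesgue measure of a set $E$ is denoted by $|E|$, and
$\|f\|_E^2=\int_E|f|^2$.

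\begin{dfn}
(i) A sequence $(v_n)$ in a Hilbert space is a \emph{Schauder basis} if every
vector is the sum of exactly one norm convergent series $\sum c_nv_n$.\\
(ii) A finite or infinite sequence $(v_n)$ of non-zero vectors is
\emph{$K$-basic} if
\[
\Big\|\sum_{n\le m}c_nv_n\Big\|\le K\Big\|\sum_{n\le N}c_nv_n\Big\|
\]
for all $m\le N$ and all scalars $c_n$.
\end{dfn}

\noindent{\bf Remarks}\\
1. By a theorem of Banach, a sequence is a Schauder basis exactly when it is
complete and $K$-basic for some $K$.\\
2. A subsequence of a $K$-basic sequence is $K$-basic, and in a $K$-basic
sequence
\begin{equation}\label{coef}
|c_m|\,\|v_m\|\le 2K\Big\|\sum_n c_nv_n\Big\|\qquad\text{for every }m.
\end{equation}
3. A Riesz basis, that is, the image of an orthonormal basis under an
isomorphism, is a Schauder basis in every order. A Schauder basis of
exponentials need not be a Riesz basis \cite{S26}.

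\medskip
The question of which domains have an orthogonal basis of exponentials goes back
to Fuglede \cite{F74}. Kolountzakis \cite{K00} showed that a convex domain with
such a basis is \emph{symmetric}, meaning that $-\Omega$ is a translate of
$\Omega$. Lev and Matolcsi \cite{LM22} showed that it must tile $\RR^d$ by
translations.

The first set without a Riesz basis of exponentials was found by Kozma, Nitzan
and Olevskii \cite{KNO23}. Wan \cite{W26} and Ortega-Cerd\`a \cite{OC26} then
excluded balls, triangles and several other classes of domains. The closest
result to ours is due to Chen and Zheng \cite{CZ26}: a convex domain with a Riesz
basis of exponentials is a symmetric polytope with symmetric facets. (A
\emph{facet} is a face of dimension $d-1$.) In these papers the frequencies are
real, and the proofs depend on the equivalence of the norm of a function with
the $\ell^2$ norm of its coefficients.

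We show that symmetry is forced as soon as every function has a unique
convergent expansion.

\begin{theorem}\label{th:convex}
Let $\Omega\subset\RR^d$ be a non-empty bounded open convex set. Suppose that
some sequence of exponentials $e_\lambda$, $\lambda\in\CC^d$, is a Schauder
basis of $L^2(\Omega)$. Then $\Omega$ is symmetric, and almost every point of
$\partial\Omega$, with respect to surface measure, lies in a facet.
\end{theorem}

Symmetric convex polygons have Riesz bases of exponentials \cite{DL22}. Hence a
convex polygon has a Schauder basis of exponentials if and only if it is
symmetric. The word ``basis'' cannot be weakened to ``complete and minimal
system'', since every bounded convex domain has such a system of exponentials
\cite{OC26}.

Convexity enters only in the last lines of the proof. If $\Omega$ has finite
perimeter, let $\partial^*\Omega$ be its reduced boundary, $\nu$ the outer unit
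normal and $\HH$ the surface measure. For a convex or Lipschitz domain
$\partial^*\Omega$ is $\partial\Omega$ less an $\HH$-null set.

\begin{dfn}
The boundary of $\Omega$ is \emph{paired by translations} if there are countably
many Borel sets $A_k$ and vectors $z_k\in\RR^d$ such that the sets
$A_1,\,A_1+z_1,\,A_2,\,A_2+z_2,\dots$ form a partition of $\partial^*\Omega$ up
to an $\HH$-null set, and
\[
\nu(x+z_k)=-\nu(x)\qquad\text{for } x\in A_k .
\]
\end{dfn}

\begin{theorem}\label{th:general}
Let $\Omega\subset\RR^d$ be a non-empty bounded open set of finite perimeter
whose boundary is not paired by translations. Then:
\begin{itemize}
\item[\rm(i)] No sequence of exponentials $e_\lambda$, $\lambda\in\CC^d$, is a
Schauder basis of $L^2(\Omega)$.
\item[\rm(ii)] For every $K$ there are $c,L_0>0$ such that a $K$-basic sequence
of exponentials in $L^2(\Omega)$ with real frequencies has at most
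$(|\Omega|-c)L^d$ frequencies in any axis-parallel cube of side $L\ge L_0$.
\end{itemize}
\end{theorem}

\noindent{\bf Example:} Let $\Omega$ be a polytope, convex or not. Suppose that
for some unit vector $u$ the facets with outer normal $u$ and those with outer
normal $-u$ have different total areas. Then $L^2(\Omega)$ has no Schauder basis
of exponentials. For orthogonal bases this is a theorem of Kolountzakis and
Papadimitrakis \cite{KP02}.

\medskip
Theorem \ref{th:convex} stops short of a characterization. We do not know
whether a convex domain with a Schauder basis of exponentials must have finitely
many facets, or whether its facets must be symmetric, as is the case for Riesz
bases by \cite{CZ26}.

In \S\ref{sec:norms} we prove an inequality for two Hilbert norms in which the
same sequence is $K$-basic. This is the main new ingredient, and it takes the
place of the lower Riesz bound. Applied to $\Omega$ and a nearby translate, it
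limits the size of exponential sums on a thin layer just outside $\Omega$. In
\S\ref{sec:density} we extract from a basis finite systems of critical density
and attach to them a limiting Christoffel function, which is sensitive to the
values of a weight on the boundary. In \S\ref{sec:main} we count dimensions to
obtain a condition like the one in Hall's marriage theorem, and deduce Theorems
\ref{th:convex} and \ref{th:general}.

Comparing expansions on nearby translates of the domain is an idea from
\cite{KNO23} and \cite{W26}. Our limit is a substitute for the stationary limits
of \cite{OC26} and \cite{CZ26}, and the use of one control measure together with
Fubini's theorem on the boundary appears in \cite{OC26}.

\mysection{Two norms with a common basis}\label{sec:norms}

Let $a$ and $b$ be non-negative Hermitian forms on a finite-dimensional space,
with $b$ definite. The eigenvalues and the trace of $a$ \emph{relative to} $b$
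are those of the matrix of $a$ in a $b$-orthonormal basis. We use the min-max
principle for these eigenvalues without comment.

\begin{theorem}\label{th:norms}
Let $v_1,\dots,v_N$ be a basis of a complex vector space which is $K$-basic for
each of two Hilbert norms $\|\cdot\|_0$ and $\|\cdot\|_1$, and suppose that
$\|v_n\|_1\le2\|v_n\|_0$ for all $n$. Let $s_1\ge\dots\ge s_N>0$ be the square
roots of the eigenvalues of $\|\cdot\|_1^2$ relative to $\|\cdot\|_0^2$. If
$0\le k\le N$ and $s_i\le2$ for all $i>k$, then
\[
\sum_{i\le k}\log(1+s_i)\le C_K\,k,
\]
where $C_K$ depends only on $K$.
\end{theorem}

We need the matrix case of Arveson's distance formula \cite{A75}.

\medskip
\noindent{\bf Theorem} (Arveson). \emph{For every $N\times N$ matrix $(U_{nm})$
there is a matrix $(T_{nm})$, with $T_{nm}=0$ for $n>m$, such that in operator
norm}
\[
\|U-T\|=\max_{l}\big\|(U_{nm})_{m\le l<n}\big\| .
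\]

\begin{proof}[Proof of Theorem \ref{th:norms}]
We first replace each inner product by a comparable triangular form. This step
is a matrix analogue of the Helson--Szeg\H o theorem \cite{HS60}.

Consider either one of the two norms. If $x$ is a unit vector in the span of
$v_1,\dots,v_l$ and $y$ is a unit vector in the span of $v_{l+1},\dots,v_N$,
then $1\le K\|x-\inner xy y\|$. Therefore
\[
|\inner xy|\le r:=\sqrt{1-K^{-2}} .
\]
Let $(a_n)$ be the orthonormal basis obtained from $(v_n)$ by the Gram--Schmidt
process starting at $v_1$, and $(b_n)$ the one obtained by starting at $v_N$ and
going backwards. All the blocks $m\le l<n$ of the matrix
$U_{nm}=\inner{a_m}{b_n}$ have norm at most $r$. By Arveson's theorem there is
an operator $X$ with $\|X-I\|\le r$ and $\inner{Xa_m}{b_n}=0$ for $n>m$. Since
$v_m$ is a combination of $a_1,\dots,a_m$ and $v_n$ is a combination of
$b_n,\dots,b_N$, we also have $\inner{Xv_m}{v_n}=0$ for $n>m$.

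Put $\kappa=1-r$. Taking the form $\inner{Xx}{y}$ for each of the two norms, we
get sesquilinear forms $h_0,h_1$ such that, for $\alpha=0,1$,
\begin{equation}\label{forms}
|h_\alpha(x,y)|\le2\|x\|_\alpha\|y\|_\alpha,\qquad
\re h_\alpha(x,x)\ge\kappa\|x\|_\alpha^2,\qquad
h_\alpha(v_m,v_n)=0\quad(n>m).
\end{equation}
Let $z\in\CC$, $|z|\le\kappa/16$. Then
\begin{equation}\label{accretive}
\re\,(h_0+zh_1)(x,x)\ge\tfrac{\kappa}{2}\|x\|_0^2
\qquad\text{whenever }\|x\|_1\le2\|x\|_0 .
\end{equation}
This applies to $x=v_n$. So the matrix of $h_0+zh_1$ in the basis $(v_n)$ is
triangular with non-zero diagonal entries, and the form $h_0+zh_1$ is
non-degenerate.

We may assume that $k\ge1$. Choose a basis $(f_i)$ which is orthonormal for
$\|\cdot\|_0$ and orthogonal for $\|\cdot\|_1$, with $\|f_i\|_1=s_i$. Put
$g_i=f_i/(1+s_i)$ for $i\le k$ and $g_i=f_i$ for $i>k$. For $x=\sum\xi_ig_i$ we
have
\begin{equation}\label{scaled}
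\|x\|_0\le|\xi|,\qquad \|x\|_1\le2|\xi|,\qquad
\|x\|_0^2+\|x\|_1^2\ge\tfrac12|\xi|^2 .
\end{equation}
Let $G(z)$ be the matrix of $h_0+zh_1$ in the basis $(g_i)$, divided into blocks
according to $i\le k$ and $i>k$. It is invertible, and $\|G(z)\|\le3$ by
\eqref{forms} and \eqref{scaled}. By \eqref{accretive} its lower right block
satisfies $\|G_{22}(z)^{-1}\|\le2/\kappa$. Hence the $k\times k$ Schur
complement
\[
\Sigma(z)=G_{11}(z)-G_{12}(z)G_{22}(z)^{-1}G_{21}(z)
\]
(which is $G(z)$ if $k=N$) is analytic, invertible and of norm at most
$C_1=3+18/\kappa$. It follows that
\[
u(z)=k\log C_1-\log|\det\Sigma(z)|
\]
is non-negative and harmonic in the disk $|z|<\kappa/16$. We estimate it at two
points.

Let $\Delta$ be the diagonal matrix with entries $1+s_1,\dots,1+s_k$. Then
$\Delta\Sigma(0)\Delta$ is the Schur complement for the matrix of $h_0$ in the
basis $(f_i)$, so its norm is at most $2+4/\kappa\le C_1$. Thus
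\[
u(0)\ge2\sum_{i\le k}\log(1+s_i).
\]
At $z_1=\kappa/32$ we get from \eqref{forms} and \eqref{scaled} that
$\re\,(h_0+z_1h_1)(x,x)\ge\kappa z_1|\xi|^2/2$. So
$\|G(z_1)^{-1}\|\le C_2=2/(\kappa z_1)$. As $\Sigma(z_1)^{-1}$ is a block of
$G(z_1)^{-1}$, we obtain $u(z_1)\le k\log(C_1C_2)$. Harnack's inequality gives
$u(0)\le3u(z_1)$, and the theorem follows.
\end{proof}

\mysection{Systems of exponentials at the critical density}\label{sec:density}

Let $\lambda\ne\lambda'$ be frequencies of a $K$-basic sequence in
$L^2(\Omega)$. By \eqref{coef},
\[
\|e_\lambda\|_\Omega\le2K\|e_\lambda-e_{\lambda'}\|_\Omega
\le2K\|e_\lambda\|_\Omega\,\sup_\Omega|1-e_{\lambda'-\lambda}| .
\]
So the frequencies are \emph{separated}: $|\lambda-\lambda'|$ is bounded below
by a positive constant depending only on $K$ and $\Omega$. Write
$Q_L=[-L/2,L/2]^d$. Throughout, $R$ denotes a positive integer.

\begin{dfn}
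A \emph{critical family} for $\Omega$ consists of numbers $L_j\to\infty$ and
finite ordered sets $\Lambda_j\subset\CC^d$ such that:\\
(i) $\re\lambda\in Q_{L_j}$ for all $\lambda\in\Lambda_j$;\\
(ii) $(e_\lambda)_{\lambda\in\Lambda_j}$ is $K$-basic in $L^2(\Omega)$, with $K$
independent of $j$;\\
(iii) the sets $\Lambda_j^R=\{\lambda\in\Lambda_j:|\im\lambda|\le R\}$ satisfy
\[
\sup_R\ \liminf_{j\to\infty}\ L_j^{-d}\,\#\Lambda_j^R\ge|\Omega| .
\]
\end{dfn}

A subsequence of a critical family is again a critical family. The proof of the
next result follows the approach of Nitzan and Olevskii \cite{NO12} to Landau's
density theorems.

\begin{theorem}\label{th:critical}
If $L^2(\Omega)$ has a Schauder basis $(e_\lambda)_{\lambda\in\Lambda}$,
$\Lambda\subset\CC^d$, then $\Omega$ has a critical family.
\end{theorem}

\begin{proof}
Let $\Lambda(L,R)=\{\lambda\in\Lambda:\re\lambda\in Q_L,\ |\im\lambda|\le R\}$.
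By separation we can choose $L_j\to\infty$ so that
$n(R)=\lim_j L_j^{-d}\#\Lambda(L_j,R)$ exists for every $R$. Take
$\Lambda_j=\Lambda(L_j,j)$, with the order of the basis. We must show that
$n(\infty):=\sup_Rn(R)\ge|\Omega|$, and we may assume that $n(\infty)$ is
finite.

Let $u_\lambda=e_\lambda/\|e_\lambda\|_\Omega$ and let $(g_\lambda)$ be the
biorthogonal system, so that $\|g_\lambda\|_\Omega\le2K$. Fix
$\phi\in C_c^\infty(\Omega)$ with $0\le\phi\le1$, and put
\[
F_\lambda(\xi)=\inner{\phi e_\xi}{g_\lambda}\inner{u_\lambda}{\phi e_\xi},
\qquad\xi\in\RR^d,
\]
with inner products in $L^2(\Omega)$. The expansion of $\phi e_\xi$ in the basis
and Plancherel's theorem give, respectively,
\begin{equation}\label{tiling}
\sum_{\lambda\in\Lambda}F_\lambda(\xi)=\|\phi\|_\Omega^2,\qquad
\int_{\RR^d}F_\lambda=\int_\Omega\phi^2u_\lambda\overline{g_\lambda}.
\end{equation}
Integrate by parts in $\inner{u_\lambda}{\phi e_\xi}$, in the variable $x_l$ for
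which $|\lambda_l-\xi_l|$ is largest, and use $\|u_\lambda\|_\Omega=1$. This
yields
\[
|F_\lambda(\xi)|\le C_\phi(1+|\lambda-\xi|)^{-2d-2}
\le C_\phi(1+|\re\lambda-\xi|)^{-d-1}(1+|\im\lambda|)^{-d-1}.
\]
Now integrate the first identity in \eqref{tiling} over $Q_L$. By the last bound
and separation,
\[
L^d\|\phi\|_\Omega^2=\sum_{\lambda\in\Lambda(L,R)}
\int_\Omega\phi^2u_\lambda\overline{g_\lambda}+O_\phi(L^d/R)+o(L^d)
\qquad(L\to\infty).
\]
The first error comes from the frequencies with $|\im\lambda|>R$, and the second
from the tails of the $F_\lambda$ across $\partial Q_L$.

Every term of the sum has modulus at most $2K$. If $|\im\lambda|\le R_0$ then
$|u_\lambda|\le C(R_0)$ on $\Omega$, and the term differs from $1$ by at most
$2KC(R_0)\|1-\phi^2\|_\Omega$. Letting $L=L_j\to\infty$ and then $R\to\infty$,
we find
\[
\|\phi\|_\Omega^2\le n(R_0)\big(1+2KC(R_0)\|1-\phi^2\|_\Omega\big)
+2K\big(n(\infty)-n(R_0)\big).
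\]
Finally let $\phi$ increase to $\one_\Omega$, and then let $R_0\to\infty$.
\end{proof}

For the rest of this section we fix a critical family, and a closed ball $B$
centered at $0$ which contains all points within distance $1$ of $\Omega$. Let
$V_j^R$ be the space of the functions
$p=\sum_{\lambda\in\Lambda_j^R}c_\lambda e_\lambda$ on $\RR^d$. It is invariant
under translations. Constants $C$ may depend on $R$, $K$, $\Omega$ and $B$, but
not on $j$. By separation, $\dim V_j^R=\#\Lambda_j^R\le CL_j^d$.

\begin{lemma}\label{lem:basic}
Fix $R$. The following hold on $V_j^R$.
\begin{itemize}
\item[\rm(i)] The trace of $\|p\|_{3B}^2$ relative to $\|p\|_\Omega^2$ is at
most $CL_j^d$.
\item[\rm(ii)] $|p(y)|^2\le CL_j^d\|p\|_{B+y}^2$ for all $y\in\RR^d$.
\item[\rm(iii)] Let $E\subset B$ be a Borel set and let $\eta>0$. For large $j$,
at most $(|E|+\eta)L_j^d$ eigenvalues of $\|p\|_E^2$ relative to
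$\|p\|_\Omega^2$ exceed $\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $L=L_j$. By \eqref{coef}, $|c_\lambda|\le C\|p\|_\Omega$ for every
$\lambda\in\Lambda_j^R$. For a fixed $\psi\in C_c^\infty(\RR^d)$ and any $m$ we
have, uniformly for $|\im\lambda|\le R$,
\begin{equation}\label{decay}
\widehat{\psi e_\lambda}(\xi)=O\big((1+|\xi-\re\lambda|)^{-m}\big).
\end{equation}
Put $Q'=Q_{L+\sqrt L}$. Summing over $\lambda$, with $m$ large, we see that
\begin{equation}\label{tail}
\text{the $L^1$ and $L^2$ norms of $\widehat{\psi p}$ on $\RR^d\setminus Q'$
are at most $o(1)\|p\|_\Omega$.}
\end{equation}

(i) Take $\psi\ge\one_{3B}$. By \eqref{decay} (with $2R$ in place of $R$),
separation and Schur's test, the matrix
$(\int\psi e_\lambda\overline{e_{\lambda'}})$ has norm at most $C$. So
$\|p\|_{3B}^2\le C\sum|c_\lambda|^2$. Each form $|c_\lambda|^2$ has trace at
most $C$ relative to $\|p\|_\Omega^2$, and (i) follows.

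(ii) By translation invariance we may take $y=0$. Choose $\psi$ with
$0\le\psi\le\one_B$ and $\psi(0)=1$. Fourier inversion and \eqref{tail} give
$|p(0)|\le|Q'|^{1/2}\|p\|_B+o(1)\|p\|_\Omega$, and $\Omega\subset B$.

(iii) We use Landau's eigenvalue count \cite{L67}. Let $\Pi$ be the orthogonal
projection of $L^2(\RR^d)$ onto the functions whose Fourier transform is
supported in $Q'$, and let $T=\Pi\one_E\Pi$. Then $0\le T\le I$,
$\tr T=|E||Q'|$, and
\[
\tr T^2=\int_E\int_E|\widehat{\one_{Q'}}(x-y)|^2\,dx\,dy=(|E|+o(1))|Q'|,
\]
because $|\widehat{\one_{Q'}}|^2/|Q'|$ is an approximate identity. Fix
$0<\tau<1$. Since $1\le t+t(1-t)/\tau$ for $\tau<t\le1$, at most
$(|E|+o(1))L^d$ eigenvalues of $T$ exceed $\tau$.

Take $\one_B\le\psi\le\one_{3B}$. If $\psi p$ is orthogonal to the corresponding
eigenvectors, then by \eqref{tail}
\[
\|p\|_E\le\tau^{1/2}\|p\|_{3B}+o(1)\|p\|_\Omega .
\]
By (i), $\|p\|_{3B}\le\tau^{-1/4}\|p\|_\Omega$ on a subspace of codimension at
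most $C\tau^{1/2}L^d$. Hence $\|p\|_E\le(\tau^{1/4}+o(1))\|p\|_\Omega$ on a
subspace of codimension at most $(|E|+C\tau^{1/2}+o(1))L^d$. It remains to take
$\tau$ small.
\end{proof}

A \emph{weight} is a bounded Borel function $w\ge0$ on $\RR^d$. If $w$ has
compact support and positive integral, define the (reciprocal) Christoffel
function
\begin{equation}\label{rhoj}
\rho_j^R(w,y)=\max_{p\in V_j^R}
\Big(2L_j^{-d/2}\re p(0)-\int w(y+z)|p(z)|^2\,dz\Big).
\end{equation}
It decreases as $w$ increases. By translation invariance it equals
$L_j^{-d}\sum_i|p_i(y)|^2$, where $(p_i)$ is any orthonormal basis of $V_j^R$ in
$L^2(w)$. Therefore
\begin{equation}\label{trace}
\int v(y)\rho_j^R(w,y)\,dy=L_j^{-d}\cdot
\Big(\text{trace of }\int v|p|^2\text{ relative to }\int w|p|^2\Big)
\end{equation}
for each compactly supported weight $v$. In particular
\begin{equation}\label{dim}
\int w(y)\rho_j^R(w,y)\,dy=L_j^{-d}\,\#\Lambda_j^R .
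\end{equation}
If $w\ge\one_\Omega$ a.e.\ and $E\subset B$ is a Borel set, then
\begin{equation}\label{upper}
\int_{3B}\rho_j^R(w,y)\,dy\le C,\qquad
\limsup_{j\to\infty}\int_Ew(y)\rho_j^R(w,y)\,dy\le|E| .
\end{equation}
The first inequality follows from Lemma \ref{lem:basic}(i). For the second, the
eigenvalues of $\int_Ew|p|^2$ relative to $\int w|p|^2$ are at most $1$, and by
Lemma \ref{lem:basic}(iii) all but $(|E|+\eta)L_j^d$ of them are at most
$\eta\sup w$.

We now construct a limit of $\rho_j^R$. Fix a countable set $\mathcal W$ which
is uniformly dense in the set of strictly positive continuous functions on $2B$.
Such functions are extended by $0$ outside $2B$. For $v\in\mathcal W$ let
$p_j^{v,R}$ be the maximizer in the definition of $\rho_j^R(v,0)$. By Lemma
\ref{lem:basic}(ii),
\[
\int v\,|p_j^{v,R}|^2=L_j^{-d/2}p_j^{v,R}(0)=\rho_j^R(v,0)\le C/\min_{2B}v .
\]
Let $\PP^R$ be the linear span of the sequences $(p_j^{v,R'})_j$ with
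$v\in\mathcal W$ and $R'\le R$, and let $\PP=\bigcup_R\PP^R$. There are
countably many generators. So, after passing to a subsequence of the critical
family, the limits
\[
m(p)=\lim_jL_j^{-d/2}p_j(0),\qquad
\sigma_{p,q}=\lim_j\,p_j\overline{q_j}\,\one_{2B}\,dz
\]
exist for all $p,q\in\PP$, the second in the weak-$*$ topology of measures on
$2B$. Write $\sigma_p=\sigma_{p,p}\ge0$. For the same reason there is one finite
positive measure $\sigma$ with respect to which all the $\sigma_{p,q}$ are
absolutely continuous.

\begin{dfn}
For a weight $w$ and $y\in\RR^d$ put
\begin{equation}\label{rho}
\rho^R(w,y)=\sup_{p\in\PP^R}\Big(2\re m(p)-\int w(y+z)\,d\sigma_p(z)\Big)
\in[0,\infty].
\end{equation}
The same supremum over $\PP$ is denoted by $\rho(w,y)$. Thus
$\rho^R\uparrow\rho$ as $R\to\infty$.
\end{dfn}

The supremum may be restricted to combinations of the generators with
coefficients in $\mathbb Q+i\mathbb Q$, so these are Borel functions of $y$. The
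measures $\sigma_p$ may be singular, and the values of $w$ on sets of Lebesgue
measure zero now matter.

\begin{lemma}\label{lem:rho}
The following hold for $\rho$ and for each $\rho^R$.
\begin{itemize}
\item[\rm(i)] If $a>0$ and $w(y+\cdot)\le a\,w'(y'+\cdot)$ $\sigma$-a.e., then
$\rho(w',y')\le a\,\rho(w,y)$.
\item[\rm(ii)] If $w_n(y_n+\cdot)\to w(y+\cdot)$ boundedly $\sigma$-a.e., then
$\rho(w,y)\le\liminf\rho(w_n,y_n)$.
\item[\rm(iii)] If $w_n(y+\cdot)\to w(y+\cdot)$ $\sigma$-a.e., and
$w/a\le w_n\le aw$ for some constant $a$, then $\rho(w_n,y)\to\rho(w,y)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows by rescaling $p$ in \eqref{rho}, and part (ii) by bounded
convergence for each fixed $p$.

In (iii) we translate the weights so that $y=0$. By (ii) we may assume that
$\rho(w,0)<\infty$. Let $H$ be the Hilbert space obtained from $\PP$ and the
form $\int w\,d\sigma_{p,q}$ by dividing out the null vectors and completing.
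Then $m=\inner{\cdot}{f}$ for some $f\in H$, and $\rho(w,0)=\|f\|^2$. Define
operators $X_n$ on $H$ by $\inner{X_np}{q}=\int w_n\,d\sigma_{p,q}$. They
satisfy $a^{-1}I\le X_n\le aI$, and $\rho(w_n,0)=\inner{X_n^{-1}f}{f}$.

For $p,q\in\PP$ the $2\times2$ matrix formed by the measures
$\sigma_p,\sigma_{p,q},\sigma_{q,p},\sigma_q$ is positive semidefinite. The
Cauchy--Schwarz inequality therefore gives
\[
\|(X_n-I)p\|^2\le\int_{\{w>0\}}\frac{(w_n-w)^2}{w}\,d\sigma_p\longrightarrow0 .
\]
So $X_n\to I$ strongly, and hence $X_n^{-1}\to I$ strongly. The proof for
$\rho^R$ is the same.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $w$ be a weight which vanishes outside $B$ and satisfies $w\ge\one_\Omega$
a.e. If $E$ is a Borel set on which $w\ge1$, then for every $R$
\[
\lim_{j\to\infty}\int_E\rho_j^R(w,y)\,dy=\int_E\rho^R(w,y)\,dy .
\]
\end{lemma}

\begin{proof}
Note that $E\subset B$, and that $w(y+\cdot)$ vanishes outside $2B$ when
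$y\in B$. For $p\in\PP^R$ we have
\[
\int_{2B}w(y+z)|p_j(z)|^2\,dz\longrightarrow\int w(y+z)\,d\sigma_p(z)
\qquad\text{in }L^1(B,dy).
\]
This holds for continuous weights by bounded convergence, and in general by
approximation in $L^1$ and Fubini's theorem. Thus every subsequence has a
further subsequence along which the convergence holds for a.e.\ $y\in B$,
simultaneously for the countably many $p$ needed in \eqref{rho}. Along it,
\eqref{rhoj} gives $\rho^R(w,y)\le\liminf\rho_j^R(w,y)$ a.e. By Fatou's lemma,
\[
\int_E\rho^R(w,y)\,dy\le\liminf_j\int_E\rho_j^R(w,y)\,dy .
\]

For the opposite inequality, we first observe that
\begin{equation}\label{cont}
\limsup_j\rho_j^R(v,0)\le\rho^R(v,0)
\end{equation}
for every strictly positive continuous $v$ on $2B$. For $v\in\mathcal W$ this is
seen by taking $p=(p_j^{v,R})_j$ in \eqref{rho}. The general case follows by
uniform approximation, since both sides are monotone and homogeneous of degree
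$-1$ in $v$.

Fix $\epsilon>0$. Choose uniformly bounded continuous weights $w_n$, vanishing
outside $B$, with $w_n\to w$ a.e. Put $w'=\max(w,w_n)+\epsilon\one_{3B}$. For
$y\in B$ we have $w'(y+\cdot)\ge w_n(y+\cdot)+\epsilon$ on $2B$, so \eqref{cont}
gives
\[
\limsup_j\rho_j^R(w',y)\le\rho^R(w_n+\epsilon,y).
\]
By Lemma \ref{lem:basic}(ii), both $\rho_j^R(w',y)$ and $\rho^R(w_n+\epsilon,y)$
are at most $C/\epsilon$ for $y\in B$. Applying \eqref{dim} to $w$ and to $w'$,
and then using \eqref{upper}, we get
\begin{align*}
\int_E\big(\rho_j^R(w,\cdot)-\rho_j^R(w',\cdot)\big)
&\le\int w\,\big(\rho_j^R(w,\cdot)-\rho_j^R(w',\cdot)\big)\\
&=\int(w'-w)\,\rho_j^R(w',\cdot)
\le\frac C\epsilon\|w_n-w\|_{L^1}+C\epsilon .
\end{align*}
Consequently
\[
\limsup_j\int_E\rho_j^R(w,y)\,dy\le\int_E\rho^R(w_n+\epsilon,y)\,dy
+\frac C\epsilon\|w_n-w\|_{L^1}+C\epsilon .
\]
By Fubini's theorem, for a.e.\ $y$ we have $w_n(y+\cdot)\to w(y+\cdot)$
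$\sigma$-a.e. For these $y$, Lemma \ref{lem:rho} shows that
$\rho^R(w_n+\epsilon,y)\to\rho^R(w+\epsilon,y)\le\rho^R(w,y)$. We finish by
letting $n\to\infty$, with bounded convergence, and then $\epsilon\to0$.
\end{proof}

\mysection{Proof of the main result}\label{sec:main}

Assume now that $\Omega$ has finite perimeter. Fix a unit vector $\theta$ such
that $\nu\cdot\theta\ne0$ $\HH$-a.e.\ on $\partial^*\Omega$. By Fubini's theorem
almost every $\theta$ will do. We think of $\theta$ as pointing upwards, and for
a Borel set $A\subset\RR^d$ we put
\[
\mu(A)=\int_{\theta^\perp}\#\big(A\cap(x'+\RR\theta)\big)\,dx' .
\]
The measure $\mu$ is translation invariant. We use three standard facts
\cite[\S\S2.11, 3.5, 3.11]{AFP00}.
\begin{itemize}
\item[(F1)] On $\partial^*\Omega$ we have $d\mu=|\nu\cdot\theta|\,d\HH$. So there
$\mu$ is finite and has the same null sets as $\HH$.
\item[(F2)] For almost every line $\ell$ parallel to $\theta$, the set
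$\Omega\cap\ell$ agrees, up to a null subset of $\ell$, with a finite union of
disjoint non-degenerate closed intervals. Their endpoints are the points of
$\partial^*\Omega\cap\ell$, and $\nu\cdot\theta$ is positive at the upper
endpoints and negative at the lower ones.
\item[(F3)] The normals of two sets of finite perimeter agree up to sign at
$\HH$-almost every common point of their reduced boundaries.
\end{itemize}
Discard a Borel null set of lines containing the exceptional ones in (F2). Let
$D$ be the union of the closed intervals on the remaining lines, and let
$\partial^+$ and $\partial^-$ be the sets of their upper and lower endpoints.
These are Borel sets, $D\subset\overline\Omega$, and $D=\Omega$ up to Lebesgue
measure zero. Write
\[
P=\mu(\partial^+)=\mu(\partial^-).
\]
Call a line \emph{$\delta$-regular} if all intervals of $D$ on it, and all gaps
between them, are longer than $\delta$. Each line is $\delta$-regular for all
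small $\delta$.

\begin{dfn}
Borel sets $\Gamma^+\subset\partial^+$ and $\Gamma^-\subset\partial^-$ are
\emph{unrelated} if $\mu(\Gamma^+\cap(\Gamma^--z))=0$ for every $z\in\RR^d$.
\end{dfn}

\begin{theorem}\label{th:hall}
If $\Omega$ has a critical family, then any two unrelated sets satisfy
\[
\mu(\Gamma^+)+\mu(\Gamma^-)\le P .
\]
\end{theorem}

\begin{proof}
We use the functions $\rho^R$, $\rho$ and the measure $\sigma$ of
\S\ref{sec:density}. Let $M>1$ and put
\[
\varepsilon_M=M^{-1/2}+\frac{4C_K}{\log M},
\]
where $C_K$ is the constant of Theorem \ref{th:norms}.

\medskip
\emph{Step 1. The weights
$w^\pm=M\one_{D\setminus\partial^\pm}+\one_{\partial^\pm}$ satisfy}
\begin{equation}\label{step1}
\int_{\partial^\pm}\rho(w^\pm,x)\,d\mu(x)\le\varepsilon_MP .
\end{equation}
We treat the upper sign. The lower one follows on replacing $\theta$ by
$-\theta$. Fix $R$, let $0<\delta<1$ be so small that $e^{2\pi R\delta}\le2$,
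and put
\[
E=(D+\delta\theta)\setminus D,\qquad w_\delta=M\one_D+\one_E .
\]
Then $|E|\le\delta P$. On $V_j^R$ consider the norms $\|p\|_0=\|p\|_D$ and
$\|p\|_1=\|p\|_{D+\delta\theta}$. Translation multiplies each exponential by a
non-zero scalar, so it commutes with taking partial sums. Hence
$(e_\lambda)_{\lambda\in\Lambda_j^R}$ is $K$-basic for both norms. Also
$\|e_\lambda\|_1=|e_\lambda(\delta\theta)|\,\|e_\lambda\|_0\le2\|e_\lambda\|_0$.

Let the $s_i$ be as in Theorem \ref{th:norms}, and let $t_1\ge t_2\ge\cdots$ be
the eigenvalues of $\|p\|_E^2$ relative to $\|p\|_0^2$. From
$\|p\|_E^2\le\|p\|_1^2\le\|p\|_0^2+\|p\|_E^2$ we get
\[
t_i\le s_i^2\le1+t_i .
\]
Fix $0<\eta<1$ and let $k$ be the number of $t_i$ greater than $\eta$. Then
$s_i\le2$ for $i>k$, so Theorem \ref{th:norms} applies. By Lemma
\ref{lem:basic}(iii), $k\le(\delta P+\eta)L_j^d$ for large $j$. Considering
separately the cases $s_i\le M^{1/4}$ and $s_i>M^{1/4}$, we see that
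\[
\frac{t_i}{M+t_i}\le M^{-1/2}+\frac{4\log(1+s_i)}{\log M}.
\]
We use this for $i\le k$, and the bound $t_i\le\eta$ for $i>k$. By
\eqref{trace},
\[
L_j^d\int_E\rho_j^R(w_\delta,y)\,dy=\sum_i\frac{t_i}{M+t_i}
\le\varepsilon_Mk+C\eta L_j^d .
\]
Let $j\to\infty$, using Lemma \ref{lem:limit}, and then $\eta\to0$. The result
is
\[
\int_E\rho^R(w_\delta,y)\,dy\le\varepsilon_M\,\delta P .
\]

Let $\partial^+_\delta$ be the part of $\partial^+$ on the $\delta$-regular
lines. The segments $x+(0,\delta)\theta$, $x\in\partial^+_\delta$, are disjoint
and lie in $E$. Therefore
\[
\int_0^1\!\!\int_{\partial^+_\delta}
\rho^R(w_\delta,x+s\delta\theta)\,d\mu(x)\,ds\le\varepsilon_MP .
\]
Fix $0<s<1$ and any point $u\in\RR^d$. For all small $\delta$, the point
$u+s\delta\theta$ lies in $D$ if $u\in D\setminus\partial^+$, in $E$ if
$u\in\partial^+$, and outside $D\cup E$ if $u\notin D$. In other words,
\[
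w_\delta(u+s\delta\theta)\longrightarrow w^+(u)\qquad(\delta\to0)
\]
at \emph{every} $u$. Lemma \ref{lem:rho}(ii) and Fatou's lemma now give
\eqref{step1} with $\rho^R$ in place of $\rho$. The bound does not depend on
$R$, so \eqref{step1} follows by monotone convergence.

\medskip
\emph{Step 2. Let $\Gamma=\Gamma^+\cup\Gamma^-$ and
$w^*=M\one_{D\setminus\Gamma}+\one_\Gamma$. Then}
\begin{equation}\label{step2}
\int_\Gamma\rho(w^*,x)\,d\mu(x)\le2\varepsilon_MP .
\end{equation}
Since the two sets are unrelated,
\[
\int_{\Gamma^+}\sigma(\Gamma^--x)\,d\mu(x)
=\int\mu\big(\Gamma^+\cap(\Gamma^--z)\big)\,d\sigma(z)=0 .
\]
We have $w^*\ge w^+$ outside $\Gamma^-$. So for $\mu$-a.e.\ $x\in\Gamma^+$ the
inequality $w^*(x+\cdot)\ge w^+(x+\cdot)$ holds $\sigma$-a.e., and then
$\rho(w^*,x)\le\rho(w^+,x)$. In the same way $\rho(w^*,x)\le\rho(w^-,x)$ for
$\mu$-a.e.\ $x\in\Gamma^-$. Now \eqref{step2} follows from \eqref{step1}.

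\medskip
\emph{Step 3. Counting dimensions.} For $0<\delta<1$ put
\[
S=D+[0,\delta]\theta,\qquad Y=\Gamma+[0,\delta]\theta\subset S,\qquad
w=M\one_{S\setminus Y}+\one_Y .
\]
Looking at each line separately, and for the second estimate only at the
$\delta$-regular lines, we find
\begin{equation}\label{volumes}
|S|\le|\Omega|+\delta P,\qquad |Y|\ge\delta\mu(\Gamma)-o(\delta).
\end{equation}
Split the integral in \eqref{dim} into its parts over $S\setminus Y$ and $Y$.
Apply \eqref{upper} to the first part and Lemma \ref{lem:limit} to the second.
For every $R$ this gives
\[
\liminf_jL_j^{-d}\,\#\Lambda_j^R\le|S|-|Y|+\int_Y\rho(w,y)\,dy .
\]
As the family is critical, the right side is at least $|\Omega|$. With
\eqref{volumes} we obtain
\begin{equation}\label{count}
\mu(\Gamma)\le P+\frac1\delta\int_Y\rho(w,y)\,dy+o(1)\qquad(\delta\to0).
\end{equation}

Let $w^*_\delta$ be equal to $M$ on
$D\setminus(\Gamma+[-\delta,\delta]\theta)$, to $1$ on the rest of $D$, and to
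$0$ outside $D$. For $0\le s\le\delta$ and every $u\in\RR^d$ we have
$w(u+s\theta)\ge w^*_\delta(u)$. Hence $\rho(w,x+s\theta)\le\rho(w^*_\delta,x)$,
and
\[
\frac1\delta\int_Y\rho(w,y)\,dy
\le\frac1\delta\int_0^\delta\!\!\int_\Gamma\rho(w,x+s\theta)\,d\mu(x)\,ds
\le\int_\Gamma\rho(w^*_\delta,x)\,d\mu(x).
\]
The set $\Gamma$ has finitely many points on each line parallel to $\theta$, so
$w^*_\delta\to w^*$ everywhere as $\delta\to0$. Moreover
$w^*/M\le w^*_\delta\le w^*$. By Lemma \ref{lem:rho}, $\rho(w^*_\delta,x)$ tends
to $\rho(w^*,x)$ and is at most $M\rho(w^*,x)$, which is integrable on $\Gamma$
by \eqref{step2}. Letting $\delta\to0$ in \eqref{count}, we conclude that
\[
\mu(\Gamma)\le P+2\varepsilon_MP .
\]
Since $\varepsilon_M\to0$ as $M\to\infty$, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
If (i) fails, then $\Omega$ has a critical family by Theorem \ref{th:critical}.
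If (ii) fails for some $K$, then for each $j$ there is a $K$-basic sequence with
at least $(|\Omega|-1/j)L_j^d$ real frequencies in a cube of side $L_j\ge j$. We
keep these frequencies and multiply by a unimodular exponential to center the
cube at $0$. This again gives a critical family. So it suffices to show that the
conclusion of Theorem \ref{th:hall} forces the boundary to be paired by
translations.

Consider collections of pairs $(A_k,z_k)$ in which the $A_k$ are disjoint Borel
subsets of $\partial^+$ of positive $\mu$-measure and the $A_k+z_k$ are disjoint
subsets of $\partial^-$. Every such collection is countable, and by Zorn's lemma
there is a maximal one. For it, the remainders
\[
Z^+=\partial^+\setminus\bigcup_kA_k,\qquad
Z^-=\partial^-\setminus\bigcup_k(A_k+z_k)
\]
are unrelated, by maximality, and have the same measure. We claim that this
measure is $0$.

Write $\partial=\partial^+\cup\partial^-$. Among the countable unions of
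translates of $Z^+$ which contain $Z^+$, choose one, $U$, for which
$\mu(\partial\cap U)$ is largest. The maximum is attained because the class is
closed under countable unions. Every translate of $U$ then meets
$\partial\setminus U$ in a $\mu$-null set. This has two consequences. First, the
sets
\[
\Gamma^+=\partial^+\cap U,\qquad\Gamma^-=\partial^-\setminus U
\]
are unrelated. Second, translation by $z_k$ carries $A_k\cap U$ onto
$(A_k+z_k)\cap U$, up to null sets.

Now $Z^+\subset U$, while $\mu(Z^-\cap U)=0$ because $Z^+$ and $Z^-$ are
unrelated. Hence $\mu(\partial^+\cap U)=\mu(\partial^-\cap U)+\mu(Z^+)$, that
is,
\[
\mu(\Gamma^+)+\mu(\Gamma^-)=P+\mu(Z^+).
\]
Theorem \ref{th:hall} gives $\mu(Z^+)=0$, as claimed.

By (F1), the sets $A_k$ and $A_k+z_k$ partition $\partial^*\Omega$ up to an
$\HH$-null set. By (F3), applied to $\Omega$ and $\Omega-z_k$, we have
$\nu(x+z_k)=\pm\nu(x)$ for almost every $x\in A_k$. The sign is minus, since
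$\nu\cdot\theta$ is positive on $\partial^+$ and negative on $\partial^-$. After
removing a null set from each $A_k$ we have the required pairing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:convex}]
A bounded convex set has finite perimeter, so by Theorem \ref{th:general} the
boundary of $\Omega$ is paired by translations. Let $A_k$ and $z_k$ be as in the
definition, with $\HH(A_k)>0$ for all $k$.

The pairing preserves $\HH$ and reverses the normal. So the surface area measure
of $\Omega$, which is the image of $\HH$ on $\partial^*\Omega$ under $\nu$, is
even. Thus $\Omega$ and $-\Omega$ have the same surface area measure. By the
uniqueness theorem of Minkowski, Aleksandrov and Fenchel--Jessen
\cite[Theorem 8.1.1]{Sch14}, two convex bodies with interior points and the same
surface area measure are translates of each other. Hence $\Omega$ is symmetric.

Finally, fix $k$ and a point $x\in A_k$. Let $H$ be the hyperplane through $x$
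perpendicular to $\nu(x)$. It supports both $\overline\Omega$ and
$\overline\Omega-z_k$, and since $\nu(x+z_k)=-\nu(x)$ these bodies lie on
opposite sides of it. Therefore
\[
A_k\subset\overline\Omega\cap(\overline\Omega-z_k)\subset\overline\Omega\cap H .
\]
As $\HH(A_k)>0$, the face $\overline\Omega\cap H$ is a facet. In the same way
$A_k+z_k$ lies in the facet $\overline\Omega\cap(H+z_k)$. These sets cover
almost all of $\partial\Omega$.
\end{proof}

\begin{thebibliography}{KNO23}

\bibitem[AFP00]{AFP00} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of
bounded variation and free discontinuity problems}, Oxford University Press,
2000.

\bibitem[A75]{A75} W. Arveson, Interpolation problems in nest algebras,
\emph{J. Funct. Anal.} 20 (1975), 208--233.

\bibitem[CZ26]{CZ26} M.-L. Chen and J. Zheng, Exponential Riesz bases on convex
bodies and cylinders, arXiv:2612.33279.

\bibitem[DL22]{DL22} A. Debernardi and N. Lev, Riesz bases of exponentials for
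convex polytopes with symmetric faces, \emph{J. Eur. Math. Soc.} 24 (2022),
3017--3029.

\bibitem[F74]{F74} B. Fuglede, Commuting self-adjoint partial differential
operators and a group theoretic problem, \emph{J. Funct. Anal.} 16 (1974),
101--121.

\bibitem[HS60]{HS60} H. Helson and G. Szeg\H o, A problem in prediction theory,
\emph{Ann. Mat. Pura Appl.} 51 (1960), 107--138.

\bibitem[K00]{K00} M. N. Kolountzakis, Non-symmetric convex domains have no
basis of exponentials, \emph{Illinois J. Math.} 44 (2000), 542--550.

\bibitem[KP02]{KP02} M. N. Kolountzakis and M. Papadimitrakis, A class of
non-convex polytopes that admit no orthonormal basis of exponentials,
\emph{Illinois J. Math.} 46 (2002), 1227--1232.

\bibitem[KNO23]{KNO23} G. Kozma, S. Nitzan and A. Olevskii, A set with no Riesz
basis of exponentials, \emph{Rev. Mat. Iberoam.} 39 (2023), 2007--2016.

\bibitem[L67]{L67} H. J. Landau, Necessary density conditions for sampling and
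interpolation of certain entire functions, \emph{Acta Math.} 117 (1967), 37--52.

\bibitem[LM22]{LM22} N. Lev and M. Matolcsi, The Fuglede conjecture for convex
domains is true in all dimensions, \emph{Acta Math.} 228 (2022), 385--420.

\bibitem[NO12]{NO12} S. Nitzan and A. Olevskii, Revisiting Landau's density
theorems for Paley--Wiener spaces, \emph{C. R. Math. Acad. Sci. Paris} 350
(2012), 509--512.

\bibitem[OC26]{OC26} J. Ortega-Cerd\`a, There are no Riesz bases of exponentials
in balls and triangles, arXiv:2609.18426.

\bibitem[Sch14]{Sch14} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski
theory}, second edition, Cambridge University Press, 2014.

\bibitem[S26]{S26} A. V. Semenov, Schauder exponential basis which is not Riesz,
arXiv:2611.10799.

\bibitem[W26]{W26} Z. Wan, Sets with no Riesz bases of exponentials,
arXiv:2609.16674.

\end{thebibliography}

\end{document}
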